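\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bZ}{\mathbb Z}\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}\newcommand{\bF}{\mathbb F}\newcommand{\bA}{\mathbb A}
\newcommand{\bG}{\mathbf G}\newcommand{\bT}{\mathbf T}\newcommand{\bH}{\mathbf H}
\newcommand{\cG}{\mathcal G}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cL}{\mathcal L}\newcommand{\cK}{\mathcal K}
\newcommand{\gog}{\mathfrak g}\newcommand{\goh}{\mathfrak h}\newcommand{\gof}{\mathfrak f}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Spin}{Spin}
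\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\cpl}{cpl}\DeclareMathOperator{\spn}{spn}

\title[Shapes of orthogonal lattices in codimension two]{Almost Polynomial Equidistribution of Orthogonal Lattices in Codimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $d\ge3$ and let $v\in\bZ^d$ be primitive with $\|v\|^2=D$. The vector $v$ has a direction $v/\sqrt D\in\mathbb S^{d-1}$ and an orthogonal lattice $\Lambda_v=v^\perp\cap\bZ^d$. Up to rotation and scaling, this lattice is a point $[\Lambda_v]$ of
$\mathcal X_{d-1}=\SL_{d-1}(\bZ)\backslash\SL_{d-1}(\bR)/\SO_{d-1}(\bR)$, called its \emph{shape}. Linnik \cite{Linnik} studied the distribution of the directions, and for $d=3$ Duke \cite{Duke} proved their equidistribution using work of Iwaniec \cite{Iwaniec}. A refinement going back to Maass \cite{Maass} and Schmidt \cite{Schmidt} concerns the sets
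\[
\mathcal Q_D=\bigl\{(v/\sqrt D,[\Lambda_v]):v\in\bZ^d\text{ primitive},\ \|v\|^2=D\bigr\}\subset\mathbb S^{d-1}\times\mathcal X_{d-1}.
\]
Aka, Einsiedler and Shapira \cite{AES,AESgrids} proved that these equidistribute, under congruence conditions on $D$ if $d\le5$. For $d=4,5$, Einsiedler, R\"uhr and Wirth \cite{ERW} removed the conditions and obtained an error $D^{-\kappa}$. For $d=3$ the stabilizer of $v$ is a torus and their method does not apply. Here the following is known, for test functions invariant under $\SO_3(\bZ)$.

\begin{theorem}[Blomer, Brumley, Radziwi\l\l\ \cite{BBR}]
Let $d=3$ and let $\psi(D)=o(\log D)$ tend to infinity. Along the square-free $D$ with $\mathcal Q_D\ne\emptyset$ for which the $L$-function of the character of $\bQ(\sqrt{-D})$ has no zero with $\Re s\ge1-20\psi\log\psi/\log D$ and $|\Im s|\le2\psi^2/\log D$, the sets $\mathcal Q_D$ equidistribute with error $O((\log\psi)^{-1/2})$.
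\end{theorem}

This error is at best $(\log\log D)^{-1/2}$. We obtain almost a power saving, for all $D$. We write $\|\varphi\|$ for the sum of the supremum and the Lipschitz constant of $\varphi$, and all integrals are taken against the invariant probability measures.

\begin{theorem}\label{t:sphere}
There is an absolute constant $A$ such that for $d=3$ and every $D\ge16$ with $\mathcal Q_D\neq\emptyset$,
\[
\Bigl|\frac1{|\mathcal Q_D|}\sum_{x\in\mathcal Q_D}\varphi(x)-\int_{\mathbb S^2\times\mathcal X_2}\varphi\Bigr|\ll D^{-1/(\log\log D)^A}\|\varphi\|.
\]
\end{theorem}

The method applies whenever the orthogonal lattice has rank two. By a \emph{lattice} we now mean an oriented positive definite $\bZ$-lattice with integral Gram matrix. Let $L$ have rank $n\ge3$ and determinant $\Delta$, and let $M$ have rank $n-2$. Let $\mathcal R(M,L)$ be the set of primitive isometric embeddings $\iota:M\to L$. Let $r(M,\spn L)$ be the average of $|\mathcal R(M,L')|$ over the proper classes $L'$ in the spinor genus of $L$, with weights $|\SO(L')|^{-1}$. We assume that this average is positive. After identifying $M\otimes\bR$ and $L\otimes\bR$ with Euclidean spaces, each $\iota$ is a point of the Stiefel manifold $\mathcal V=\SO_n(\bR)/\SO_2(\bR)$. It also has an orthogonal lattice $\Lambda_\iota=\iota(M)^\perp\cap L$. For a function $\varphi$ on $\mathcal V\times\mathcal X_2$ put
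\[
\nu_{M,L}(\varphi)=\frac1{r(M,\spn L)}\sum_{\iota\in\mathcal R(M,L)}\varphi(\iota,[\Lambda_\iota]).
\]

Let $\min M$ be the least squared length of a non-zero vector of $M$. It has been conjectured \cite[Conj.~1.1]{KWY} that $\mathcal R(M,L)\ne\emptyset$ once $\min M$ is large in terms of $L$. This is false as stated, because of Hermitian structures (Appendix~\ref{a:example}). To measure these, let $u(M)$ be the least integer $u\ge1$ such that $u\Delta\det M$ is a square and $M$ has a skew-adjoint endomorphism with square $-u$. If there is no such $u$, as happens whenever $n$ is odd, put $u(M)=\infty$. Set
\[
m(M)=\min\{\min M,\,u(M)\}.
\]

\begin{theorem}\label{t:main}
There is $A=A(n)$ such that if $m=m(M)\ge16$, then for every $\varphi$ on $\mathcal V$
\[
\Bigl|\nu_{M,L}(\varphi)-\int_{\mathcal V}\varphi\Bigr|\ll_n\Delta^A\,m^{-1/(\log\log m)^A}\|\varphi\|.
\]
\end{theorem}

No condition is imposed on the square class, the size or the factorization of $\det M$. Taking $\varphi=1$ gives an asymptotic formula for $|\mathcal R(M,L)|$ and the following.

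\begin{corollary}\label{c:lg}
There are $C,A$ depending only on $n$ such that $L$ primitively represents every $M$ which is primitively represented by its spinor genus and satisfies
\[
m(M)\ge\exp\bigl(C\log(2\Delta)(\log\log16\Delta)^A\bigr).
\]
So the conjecture holds for all odd $n$. For even $n$ it holds apart from lattices that are Hermitian over one of finitely many imaginary quadratic orders.
\end{corollary}

For the shapes to equidistribute, $\Lambda_\iota$ must not be a multiple of a small form. Let $e(M)$ be the exponent of $M^*/M$ and put $d_0(M)=e(M)^2/\det M$. If $M^*/M$ is cyclic, then $d_0(M)=\det M$.

\begin{theorem}\label{t:joint}
There is $A=A(n)$ such that if $2\le m\le\min\{\min M,d_0(M)\}$, then
\[
\Bigl|\nu_{M,L}(\varphi)-\int_{\mathcal V\times\mathcal X_2}\varphi\Bigr|\ll_n\Delta^A\,m^{-1/(\log\log(16\det M))^A}\|\varphi\|.
\]
\end{theorem}

The spinor genus of $\bZ^3$ has one class, so Theorem~\ref{t:sphere} is the case $L=\bZ^3$, $M=\langle D\rangle$.

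We stress two limitations. First, we do not reach a true power saving. Second, we need many split primes of size $(\log D)^{O(1)}$. We take these from the zero-free half-plane $\Re s>7/8$ for Dirichlet $L$-functions, proved in the recent preprint \cite{QRH}. It enters only in Lemma~\ref{l:primes}, and any fixed zero-free half-plane for real characters would serve as well.

\subsection{Diagonal Dynamics and Small Split Primes}
In codimension at least three the stabilizer is semisimple. There the local-global principle is due to Ellenberg and Venkatesh \cite{EV}, with a splitting condition in codimensions three and four. Einsiedler, Lindenstrauss, Mohammadi and Wieser \cite{ELMW}, building on \cite{EMMV}, made it effective and removed that condition. In codimension two the case $n=3$ is the theorem of Duke and Schulze-Pillot \cite{DSP}. For $n=4$ and primitive $M$, Kim, Wieser and Yang \cite{KWY} proved a lower bound for $|\mathcal R(M,L)|$, assuming that two fixed primes split. Like \cite{AES}, they use ineffective measure rigidity for diagonalizable actions \cite{EL}.

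We use invariance under many split primes, and no measure rigidity. The main step is Proposition~\ref{p:flat}. It says that the position of a point of the orbit modulo a power of a suitable prime $p$ cannot be confined to a sparse set, even if that set may depend on a lot of other information about the point. Suppose that it could be. The set of points where this happens meets one of its translates under the torus in a large set. On the intersection the position lies in two sparse sets, in general relative position. By expansion in finite groups their intersection is sparser by a power of $p$. After a few steps it is empty, a contradiction. We then average the test function over all divisors of a product of small split primes. A bias of the orbit would produce a sparse set of the forbidden kind. The rate comes from the number of these divisors.

Several ingredients are borrowed. Averaging over translates is taken from Linnik's method and from \cite{Venkatesh}. Intersections of Hecke translates appear in \cite{BL}, and the sum-product treatment of multiplicative subgroups in \cite{BGK} is an abelian precedent. The expansion argument is that of Bourgain and Gamburd \cite{BG}. We pass from characteristic zero to most primes as in Gallagher's larger sieve \cite{Gallagher}. Closing lemmas and equidistribution in stages are used in \cite{ELMW,KWY}.

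\section{Reformulation within Homogeneous Dynamics}

From now on implicit constants and the constants $A,A_i,c,c_1,\kappa$ depend only on $n$. The expression $X^{O(1)}$ may include a constant factor. We recall that a lattice of determinant $\Delta$ has a reduced basis whose vectors have squared length $O(\Delta)$, and in which a vector of length $\rho$ has coordinates $O(\rho)$.

\subsection{Ambient spaces}
Let $V=L\otimes\bQ$ and let $\Pi\subset V$ be an oriented plane. Put
\[
\Lambda=L\cap\Pi,\quad M=L\cap\Pi^\perp,\quad D=\det\Lambda,\quad E=\bQ(\sqrt{-D}).
\]
Let $D_0$ be the determinant of the Gram matrix of $\Lambda$ after division by the greatest common divisor of its entries. The subgroup $\bT=\Spin(\Pi)$ of $\Spin(V)$ is a one-dimensional torus split by $E$. We consider three ambient groups.
\begin{itemize}
\item[(O)] $\bG=\bG_1=\Spin(V)$.
\item[(S)] $\bG=\bG_1\times\SL_2$ with $\bG_1=\Spin(V)$. An oriented basis of $\Lambda$ gives a map $\bT\to\SL_2$, and we embed $\bT$ diagonally.
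\item[(U)] $n\ge4$, $J\in\End(L)$ is skew-adjoint with $J^2=-u$ and $J\Pi=\Pi$, and $\bG=\bG_1$ is the centralizer of $J$ in $\Spin(V)$.
\end{itemize}
Put $S=\Delta u$ in case (U) and $S=\Delta$ otherwise. The derived groups $\bG^+$ and $\bG_1^+$ are simply connected. In case (U), $\bG^+$ is the special unitary group and $\bG=\bG^+\rtimes\bT$. In the other cases $\bG=\bG^+$. The torus $\bT$ is non-central in every simple factor.

Let $X=\bG(\bQ)\backslash\bG(\bA)$ with Haar probability measure $m_X$. Let $K=\prod K_p<\bG(\bA_f)$ be the stabilizer of $L$, and of $\bZ^2$ in case (S). Let $K(N)$ consist of the elements acting trivially on these lattices modulo $N$. A function has \emph{level} $N$ if it is $K(N)$-invariant. The norm $\|f\|$ is the sum of $\sup|f|$ and the Lipschitz constant of $f$ along $\bG(\bR)$. We use a fixed left invariant metric on $\SL_2(\bR)$ and the bi-invariant metric that $V$ induces on $\bG_1(\bR)$.

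\subsection{The orbit of the stabilizing torus}
Let $\Omega=\bT(\bQ)\backslash\bT(\bA)$ with Haar probability measure $\mu$. In case (S) choose $g_\Lambda\in\SL_2(\bR)$ so that the form on $\Lambda=\bZ^2$ is $\sqrt D\,\|g_\Lambda^{-1}\cdot\|^2$. Otherwise put $g_\Lambda=1$. Define
\[
x(t)=\bG(\bQ)tg_\Lambda,\qquad \mu(f)=\int_\Omega f(x(t))\,d\mu(t).
\]
In case (S) the second component of $x(t)$ lies above the shape of $t_f\Lambda$.

The \emph{complexity} $\cpl(\Pi)$ is the least operator norm of an element of $\End(L)$ that commutes with $\bT$ but not with $\bG_1$. The orthogonal projection onto $\Pi$, multiplied by $D$, shows that $\cpl(\Pi)\le D$.

\begin{theorem}\label{t:dyn}
Let $2\le m\le\cpl(\Pi)$, and in case \textup{(S)} assume also $m\le D_0$. Then for $f$ of level $N$
\[
|\mu(f)-m_X(f)|\ll SN\,m^{-1/(\log\log16D)^A}\|f\|.
\]
\end{theorem}

In case (O) we will remove the dependence on $D$. This is where case (U) is needed.

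\begin{theorem}\label{t:dyn2}
In case \textup{(O)} let $16\le m\le\cpl(\Pi)$. Then for $f$ of level one
\[
|\mu(f)-m_X(f)|\ll\Delta\,m^{-1/(\log\log m)^A}\|f\|.
\]
\end{theorem}

\subsection{Discriminants, complexity and class numbers}
Suppose that a non-scalar endomorphism $C$ of a binary lattice has the two isotropic lines as eigenlines. Then $v\mapsto\det(v,Cv)$ is a non-zero integral multiple of the associated primitive quadratic form, and has discriminant $(\operatorname{tr}C)^2-4\det C$. Hence
\begin{equation}\label{e:binary}
D_0\le4\det C.
\end{equation}

\begin{lemma}\label{l:cpl}
In cases \textup{(O)} and \textup{(S)}, both $m(M)$ and $\min\{\min M,D_0\}$ are $\ll\Delta^5\cpl(\Pi)^4$. Moreover $D\le\Delta\det M$ and $D_0\ge\Delta^{-3}d_0(M)$.
\end{lemma}
\begin{proof}
Let $C$ realize the complexity. One of $\Delta(C\pm C^*)\in\End(L)$ is not scalar; call it $C_1$. Suppose that $C_1$ is skew and $C_1^2=-u$ is scalar. Then $u\le4\Delta^2\|C\|^2$, and $C_1$ acts on $M$ and on $\Lambda$. So $uD$ is a square, $u(M)\le u$, and $D_0\le4u$ by \eqref{e:binary}. Otherwise one of $C_1,C_1^2$ is a non-scalar symmetric map $C_2$. It acts on $\Pi$ by an integer $\lambda$. Then $C_2-\lambda$ sends some reduced basis vector of $L$ to a non-zero vector of $M$, of squared length $\ll\Delta^5\|C\|^4$.

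The group $L/(M\oplus\Lambda)$ embeds in both $M^*/M$ and $\Lambda^*/\Lambda$ with index dividing $\Delta$. So $D\le\Delta\det M$ and $e(M)\le\Delta e(\Lambda)$. Finally $D_0=e(\Lambda)^2/D$.
\end{proof}

\begin{lemma}\label{l:class}
There are at most $S^{O(1)}$ orbits of $\bG(\bR)K$ on $X$, and each has measure at least $S^{-O(1)}$.
\end{lemma}
\begin{proof}
The factor $\SL_2$ has a single orbit. By reduction theory the lattices $g_fL$, with the endomorphism $J$ in case (U), fall into $S^{O(1)}$ proper isometry classes. The spinor norm of an isometry between two of them is positive, and is a unit modulo squares at all primes not dividing $2\Delta$. If it is trivial, the two lattices belong to the same orbit. So each class accounts for at most $2\Delta$ orbits. The orbits have comparable measures, since finite groups of integral $n\times n$ matrices have bounded order.
\end{proof}

\subsection{Proof of Theorems \ref{t:main} and \ref{t:joint}}
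Let $X_1=\Spin(V)(\bQ)\backslash\Spin(V)(\bA)$. Let $\mathcal S$ be the set of pairs $(g,\iota)$ with $g\in\Spin(V)(\bA)$ and $\iota\in\mathcal R(M,g_fL)$, modulo $\Spin(V)(\bQ)$. We give $\mathcal S$ the measure obtained from $m_{X_1}$ by counting along the fibres. The measure $m_{X_1}$ projects to the mass measure on the spinor genus (see \cite[\S2]{ELMW}), so $\mathcal S$ has total mass $r(M,\spn L)$.

Let $X_L\subset X_1$ be the set where $g_fL$ is properly isometric to $L$. For $e\in\mathcal V$, $g\in X_L$ and $z\in\mathcal X_2$, let $f_e(g,z)$ be the average of $\varphi(\sigma g_\infty e,z)$ over the $\sigma\in\SO(V)$ with $\sigma g_fL=L$. Put $f_e(g,z)=0$ for $g\notin X_L$. Then $f_e$ has level one, $\|f_e\|\ll\|\varphi\|$ and $\int f_e=m_{X_1}(X_L)\int\varphi$. Moreover
\[
\int_{\mathcal S}f_{g_\infty^{-1}\iota}\bigl(g,[\iota(M)^\perp\cap g_fL]\bigr)=m_{X_1}(X_L)\sum_{\iota\in\mathcal R(M,L)}\varphi(\iota,[\Lambda_\iota]).
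\]

Put $\Pi=\iota(M)^\perp$. The adelic points of $\Spin(\Pi)$ act on the pairs with this $\iota$ by left multiplication on $g$. This preserves the measure and the point $e=g_\infty^{-1}\iota$. So the left hand side is an integral over $\mathcal S$ of averages over torus orbits. Each average is $\mu(f)$ for the lattice $g_fL$, the plane $\Pi$, and the right translate $f$ of $f_e$ by $g$. The lattice $g_fL$ has determinant $\Delta$ and meets $\Pi^\perp$ in a copy of $M$.

We apply Theorem~\ref{t:dyn2} if $\varphi$ is a function on $\mathcal V$, and case (S) of Theorem~\ref{t:dyn} for the joint statement. If $m$ is at most a fixed power of $2\Delta$, the trivial bound on each average suffices. Otherwise Lemma~\ref{l:cpl} lets us apply these theorems with $m^{1/10}$ in place of $m$, and gives $\log D\ll\log\det M$. After increasing $A$, each average is therefore within the claimed error of $m_{X_1}(X_L)\int\varphi$. We divide by $r(M,\spn L)\,m_{X_1}(X_L)$ and use Lemma~\ref{l:class}.\qed

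\section{Further Setup and Reduction to a Flatness Estimate}\label{s:setup}

In Sections~\ref{s:setup}--\ref{s:dyn} we prove Theorem~\ref{t:dyn}. We may assume that $m$ is large and that $SN\le m\le D$. Put $Y_0=\max\{S,(\log D)^{20}\}$.

\subsection{Choosing the primes}
We call a prime \emph{usable} if it splits in $E$ and does not divide $2SND$.

\begin{lemma}\label{l:primes}
For $Y\ge(\log D)^{20}$ there are at least $Y^{2/3}$ usable primes in $[Y,2Y]$.
\end{lemma}
\begin{proof}
By \cite[Thm.~1.1]{QRH}, Dirichlet $L$-functions have no zeros in $\Re s>7/8$. For the character $\chi$ of $E$ the explicit formula therefore gives $\sum_{q\le x}\chi(q)\log q\ll x^{7/8}\log^2(Dx)$. This is $o(x)$ for $x\ge(\log D)^{20}$. Now use the prime number theorem and discard the $O(\log D)$ prime divisors of $2SND$.
\end{proof}

Let $w,\bar w$ span the isotropic lines of $\Pi\otimes E$. For each usable $q$ fix an embedding $E\subset\bQ_q$. After scaling $w$ and $\bar w$ we have $L_q=\bZ_qw\oplus\bZ_q\bar w\oplus M_q$. Choose $a_q\in\bT(\bQ_q)$ with
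\[
a_qw=q^2w,\qquad a_q\bar w=q^{-2}\bar w.
\]
The group $K_q^+=K_q\cap\bG^+(\bQ_q)$ is hyperspecial, and $K_q=K_q^+\bT(\bZ_q)$.

Translation by $a_q$ preserves $\mu$. Suppose that $\cE\subset\Omega$ has measure $\eta$, and let $q,q'$ range over a set of $R\ge4/\eta$ usable primes. Applying Cauchy--Schwarz to the sum of the indicator functions of the sets $\cE a_q^{-1}$ gives
\begin{equation}\label{e:rec}
\frac1{R^2}\sum_{q\ne q'}\mu\{t\in\cE:ta_qa_{q'}^{-1}\in\cE\}\ge\eta^2-\frac\eta R\ge\frac34\eta^2.
\end{equation}

\subsection{Reduced representatives}
Choose representatives $g_i$ for $\bG_1(\bQ)\backslash\bG_1(\bA_f)/(K\cap\bG_1)$. By weak approximation we may take them trivial at all primes up to $m$. Every auxiliary prime below will be at most $m$. Fix a reduced basis of each $L_i=g_iL$.

For $t\in\Omega$ choose, measurably, a representative $\xi(t)=\sigma_ttg_\Lambda$ of $x(t)$, with $\sigma_t\in\bG(\bQ)$, whose finite part lies in $g_{i(t)}K$. In case (S) we also require the real $\SL_2$-component of $\xi(t)$ to send $\sqrt{-1}$ into the standard fundamental domain. Let $y(t)$ be the imaginary part of that point. In the other cases put $y(t)=1$. The component $\xi_q(t)$ lies in $K_q$ for $q\le m$. For $a\in\bT(\bA_f)$ define $\gamma(t,a)\in\bG(\bQ)$ by
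\begin{equation}\label{e:cocycle}
\xi(ta)=\gamma(t,a)\,\xi(t)\,a.
\end{equation}

A \emph{shift of scale} $Y\ge Y_0$ is an element $a=a_q$ or $a=a_qa_{q'}^{-1}$, with $q\ne q'$ usable primes in $[Y,2Y]$. For such $a$,
\begin{equation}\label{e:local}
\gamma(t,a)=\xi_q(ta)\,a_q^{-1}\,\xi_q(t)^{-1}\quad\text{in }\bG(\bQ_q).
\end{equation}
The \emph{height} of a rational matrix is the maximum of its common denominator and the resulting numerators. We write the first component of $\gamma(t,a)$ in the bases of $L_{i(t)}$ and $L_{i(ta)}$.

\begin{lemma}\label{l:height}
For a shift $a$ of scale $Y$, the element $\gamma(t,a)$ has height at most $Y^{10}$.
\end{lemma}
\begin{proof}
The denominator divides $N_a=q^2$ or $(qq')^2$ respectively. The first component is an isometry, so its entries are $O(\Delta^{1/2})$. The second component $\left(\begin{smallmatrix}\alpha&\beta\\c&\alpha'\end{smallmatrix}\right)$ maps one point of the fundamental domain to another. If $c\ne0$, then
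\begin{equation}\label{e:siegel}
y(t)y(ta)\le c^{-2}\le N_a^2,
\end{equation}
and all entries are $\ll\sqrt{y(t)y(ta)}\le N_a$. If $c=0$, then $|\alpha|,|\alpha'|\le N_a$, and comparing real parts gives $|\beta|\le N_a$.
\end{proof}

\subsection{Spectral gap}
We use the following form of property $(\tau)$, see \cite{Clozel} and \cite[Thm.~4.1 and (4.1)]{EMMV}.

\begin{theorem}\label{t:tau}
Let $\mathbf F$ be a simply connected semisimple $\bQ$-group and let $K'<\mathbf F(\bQ_q)$ be hyperspecial. Suppose that $g\in\mathbf F(\bQ_q)$ lies outside $K'$ in every $\bQ_q$-simple factor. Then $|\langle gf_1,f_2\rangle|\ll q^{-\kappa}$ for all $K'$-invariant unit vectors $f_1,f_2\in L^2_0(\mathbf F(\bQ)\backslash\mathbf F(\bA))$. Here $\kappa>0$ and the implicit constant depend only on $\dim\mathbf F$.
\end{theorem}

Let $f^+$ be the average of $f$ over the $\bG^+(\bA)$-orbits in $X$. It is constant in cases (O) and (S), and is a function on $\Omega$ in case (U). In all cases $\mu(f^+)=m_X(f)$. For usable $q$ and $K_q$-invariant $f$, put $T_qf(x)=\int_{K_q}f(xka_q)\,dk$. Then
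\[
\|T_qf\|_2^2=\int_{K_q^+}\langle f,a_q^{-1}ka_qf\rangle\,dk.
\]
Outside a proportion $O(1/q)$ of the $k$, the element $a_q^{-1}ka_q$ satisfies the hypothesis of Theorem~\ref{t:tau}. We apply that theorem on each $\bG^+(\bA)$-orbit. After decreasing $\kappa$ we get, for large $q$,
\begin{equation}\label{e:gap}
\|T_qf\|_2\le q^{-\kappa}\|f\|_2\qquad\text{if }f^+=0.
\end{equation}

\begin{lemma}\label{l:pointwise}
There is $A_1$ with the following property. Let $Q\ge Y_0$, let $F$ have level at most $Q^5$ and $\|F\|\ll1$, and let $p\ge Q^{A_1}$ be usable. If $y(t)\le Q^5$, then $T_pF(x(t))=F^+(x(t)a_p)+O(1/Q)$.
\end{lemma}
\begin{proof}
We have $T_pF^+(x)=F^+(xa_p)$. The function $T_p(F-F^+)$ has the same level as $F$ and bounded Lipschitz constant. So it varies by $O(1/Q)$ on a neighbourhood of $x(t)$, which has measure $Q^{-O(1)}$ by Lemma~\ref{l:class}. Its $L^2$-norm is $O(p^{-\kappa})$ by \eqref{e:gap}.
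\end{proof}

\subsection{Flatness}
For usable $p$ let $K_p(p^j)=K_p\cap K(p^j)$, and define
\[
\Theta_p=K_p/\bT(\bZ_p)K_p(p^4),\qquad\theta_p(t)=\text{the class of }\xi_p(t)\text{ in }\Theta_p.
\]
Let $\cG_p$ and $\bar\cG_p$ be the images of $K_p^+$ modulo $K_p(p^4)$ and modulo $K_p(p)$. The group $\cG_p$ acts transitively on $\Theta_p$. If the shift $a$ does not involve $p$, then \eqref{e:cocycle} gives
\begin{equation}\label{e:theta}
\theta_p(ta)=\gamma(t,a)\theta_p(t).
\end{equation}
The next two statements are proved in Sections~\ref{s:dyn} and~\ref{s:nc} respectively.

\begin{proposition}[Flatness]\label{p:flat}
There is $A_2\ge1$ with the following property. Let $0<\varepsilon\le\frac12$ and $P\ge Y_0$. Let $\cZ$ be a finite measurable partition of $\Omega$ on whose cells $i(t)$ is constant, and write $z(t)$ for the cell of $t$. Assume that $\log(|\cZ|P)\le\varepsilon^{A_2}\log m$. Then there is a usable prime $p\in[P,2P]$ such that, for every family $(B_z)_{z\in\cZ}$ of subsets of $\Theta_p$ of density at most $P^{-\varepsilon}$,
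\[
\mu\{t:\theta_p(t)\in B_{z(t)}\}\le4P^{-\varepsilon^{A_2}}.
\]
\end{proposition}

\begin{lemma}[Non-divergence]\label{l:nondiv}
There are $A_0$ and $c_1>0$ such that $\mu\{t:y(t)>Y^5\}\le2Y^{-c_1}$ whenever $Y_0\le Y\le m^{1/A_0}$.
\end{lemma}

\subsection{Proof of Theorem \ref{t:dyn}}
We may assume that $f^+=0$ and $\|f\|\le1$. Put $\cL=\log\log16D$ and $b=\lfloor\cL^{-A_2-2}\log m\rfloor$. We may assume that $b$ is large and that $b\ge\log(SN)$, as the claim is trivial otherwise. Choose $b$ usable primes in $[(\log D)^{20},2(\log D)^{20}]$ and let $Q$ be their product. Then $Q\ge\max\{e^b,Y_0\}$ and $\log Q\ll b\cL$. For $k\mid Q$ put $a_k=\prod_{q\mid k}a_q$, and define
\[
\Phi(x)=2^{-b}\sum_{k\mid Q}f(xa_k).
\]
This function has level $NQ^4\le Q^5$, and $\|\Phi\|\le1$. Write $\langle a_kf,a_{k'}f\rangle=\langle Tf,f\rangle$, where $T$ is a product of operators $T_q$ or $T_q^*$, one for each prime dividing exactly one of $k,k'$. By \eqref{e:gap} each factor has norm at most $\frac13$. Hence
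\begin{equation}\label{e:var}
\|\Phi\|_2^2\le\bigl(\tfrac12+\tfrac16\bigr)^b\le e^{-2b/5}.
\end{equation}

Partition the set $\{y(t)\le Q^5\}$ so that on each cell $i(t)$ is constant, the finite part of $\xi(t)$ is constant modulo $K(NQ^4)$, and its real part varies by at most $1/Q$. Partition the complement according to $i(t)$. This needs $Q^{O(1)}$ cells. Put $P=Q^{A_1}$ and define $\varepsilon$ by $P^{-\varepsilon}=e^{-b/20}$. Then $\cL^{-1}\ll\varepsilon\le\frac12$. The hypothesis of Proposition~\ref{p:flat} holds by the choice of $b$, and we let $p$ be the prime it provides.

Put $F=|\Phi|^2$. Let $\Omega'$ be the set of $t$ with $y(t)\le Q^5$ and $F^+(x(t)a_p)\le e^{-3b/10}$. By \eqref{e:var}, Markov's inequality and Lemma~\ref{l:nondiv}, its complement has measure $\ll e^{-b/10}+Q^{-c_1}$. Lemma~\ref{l:pointwise} gives $T_pF(x(t))\ll e^{-3b/10}$ on $\Omega'$.

In each cell $z$ that meets $\Omega'$ choose a point $t_z\in\Omega'$. The function $k\mapsto\Phi(x(t_z)ka_p)$ on $K_p$ factors through $\Theta_p$, because $a_p^{-1}K_p(p^4)a_p\subset K_p$. Let $B_z$ consist of the classes of the elements $\xi_p(t_z)k$ with $|\Phi(x(t_z)ka_p)|>e^{-b/10}$. By Chebyshev's inequality $B_z$ has density $\ll e^{-b/10}$, hence at most $P^{-\varepsilon}$. For the other cells put $B_z=\emptyset$.

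For $t\in z\cap\Omega'$ and $k=\xi_p(t_z)^{-1}\xi_p(t)$, the definition of the cells gives
\[
\Phi(x(t)a_p)=\Phi(x(t_z)ka_p)+O(1/Q).
\]
This is $O(e^{-b/10})$ unless $\theta_p(t)\in B_z$. By invariance of $\mu$ and Proposition~\ref{p:flat},
\[
|\mu(f)|=\Bigl|\int\Phi(x(t)a_p)\,d\mu(t)\Bigr|\ll e^{-b/10}+Q^{-c_1}+P^{-\varepsilon^{A_2}}\ll\exp\bigl(-b/\cL^{A_2+1}\bigr).
\]
This proves the theorem with $A=2A_2+4$.\qed

\section{Non-Concentration}\label{s:nc}

\subsection{Tensors and weights}
Let $r$ be the constant of Jordan's theorem in dimension $n^2$. Thus a finite linear group of at most that dimension, of order prime to the characteristic, has an abelian normal subgroup of index at most $r$. Put
\[
\gog=\Lie\bG_1^+\subset V\otimes V,\qquad W_0=\gog\oplus\gog^{\otimes r}.
\]
Let $W$ be the orthogonal complement of the $\bG_1$-invariants in $W_0\otimes W_0=\End(W_0)$, and put $d=\dim W$. The group $\bG_1$ acts on $W$ through its adjoint group and has no invariants there.

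We view $W$ and $\End(W)=W\otimes W$ as subspaces of sums of tensor powers of $V$. Each $L_i$ then provides lattices and coordinates. In these coordinates both spaces are defined by integral linear equations with coefficients $S^{O(1)}$.

We decompose tensors into weight spaces for $\bT$, giving $w$ the weight $1$. So $a_q$ acts by $q^{2j}$ in weight $j$. Let $W^+$ and $W^-$ be the sums of the weight spaces in $W\otimes E$ with $j\ge0$ and with $j\le0$. They are complex conjugates of each other. Put $W^\pm(t)=\sigma_tW^\pm$, and define $\End(W)^\pm(t)$ in the same way. In case (S), let $\ell^+(t),\ell^-(t)\subset E^2$ be the images of $Ew$ and $E\bar w$ under the second component of $\sigma_t$. Note that $W^\pm(ta)=\gamma(t,a)W^\pm(t)$, and likewise for $\ell^\pm$.

The lattice $L_{i(t)}\cap\sigma_t\Pi$ has determinant $D$, so it has a basis of squared lengths $O(D)$. The lines $\ell^\pm(t)$ are the isotropic lines of a reduced integral form of determinant $D$. Hence
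\begin{equation}\label{e:heights}
\text{all these subspaces are defined by linear equations over }\bZ[\sqrt{-D}]\text{ with coefficients }D^{O(1)}.
\end{equation}

Over $\bQ_q$ we have $W^\pm(t)=\xi_q(t)W^\pm$, and the weight decompositions are defined over $\bZ_q$. So \eqref{e:local} gives the following for $\gamma=\gamma(t,a)$ and $v\in W$, and likewise for $\End(W)$:
\begin{equation}\label{e:star}
v\text{ and }\gamma v\text{ integral at }q\ \Longrightarrow\ v\in W^-(t)\text{ and }\gamma v\in W^+(ta)\text{ modulo }q.
\end{equation}
For the second component $\gamma_2$ in case (S) it gives
\begin{equation}\label{e:rankone}
\begin{aligned}
q^2\gamma_2\bmod q&\text{ has kernel }\ell^-(t)\text{ and image }\ell^+(ta),\\
q^2\gamma_2^{-1}\bmod q&\text{ has kernel }\ell^+(ta)\text{ and image }\ell^-(t).
\end{aligned}
\end{equation}

\subsection{A closing lemma}

\begin{lemma}\label{l:lie}
Let $\goh\subset\Lie\bG_1$ be a rational subalgebra that contains $\Lie\bT$ and has the same commutant in $\End(V)$ as $\bG_1$. Then $\goh=\Lie\bG_1$.
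\end{lemma}
\begin{proof}
We work over $\bC$. Let $U_0$ be the eigenspace of $J$ containing $w$ in case (U), and $U_0=V\otimes\bC$ otherwise. The form on $V$ is definite, so $\goh$ acts semisimply. By the hypothesis it acts irreducibly on $U_0$. The weights of $\bT$ give gradings $\Lie\bG_1=\mathfrak l_{-1}\oplus\mathfrak l_0\oplus\mathfrak l_1$ and $\goh=\goh_{-1}\oplus\goh_0\oplus\goh_1$. We have $\goh_1w=0$ and $\goh_0w=\bC w$. So by Poincar\'e--Birkhoff--Witt the weight zero space of $U_0$ equals $\goh_{-1}w$. The map $x\mapsto xw$ is injective on $\mathfrak l_{-1}$ with values in that space, whence $\goh_{-1}=\mathfrak l_{-1}$. Complex conjugation gives $\goh_1=\mathfrak l_1$. These two spaces and $\Lie\bT$ generate $\Lie\bG_1$.
\end{proof}

\begin{proposition}\label{p:closing}
There is $A_0$ such that for $Y_0\le Z\le m^{1/A_0}$, every $i$ and every non-zero $v\in W\otimes E$,
\[
\mu\{t:i(t)=i,\ v\in W^\pm(t)\}\le1/Z.
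\]
In case \textup{(S)} also $\mu\{t:\ell^\pm(t)=\ell\}\le1/Z$ for every line $\ell\subset E^2$.
\end{proposition}
\begin{proof}
By conjugation it suffices to treat the sign $+$. If the second claim fails, then \eqref{e:rec} gives $t$ and a shift $a$ of scale $Z^2$ with $\ell^+(t)=\ell^+(ta)$. Then $\gamma_2$ preserves both lines $\ell^\pm(t)$, and it is not scalar by \eqref{e:rankone}. Clearing denominators and using \eqref{e:binary} gives $D_0\le Z^{O(1)}$. This contradicts $D_0\ge m$.

Now suppose that the first claim fails for some $i$. Put $Z_s=Z^{B^s}$ with a large constant $B$.

\emph{Step 1, A maximal subspace.} Let $\omega_k$ be the largest measure of a set
\[
\cE_U=\{t:i(t)=i,\ U\subset W^+(t)\}
\]
with $U\subset W\otimes E$ of dimension $k$. Then $\omega_1>1/Z$, and $\omega_k=0$ for $k>d$. Put $j_k=k(d^2+1)$ and take the largest $k$ with $\omega_k\ge1/Z_{j_k}$. Fix $U$ such that $\cE=\cE_U$ has measure $\eta=\omega_k$.

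Let $\cC_s\subset\End(W)$ be the commutant of the set of $\gamma\in\bG_1(\bQ)$ that preserve $U$ and have height at most $Z_s$ in the basis of $L_i$. These algebras decrease with $s$. So $\cC_s=\cC_{s+1}$ for some $s$ with $j_k\le s<j_k+d^2$. For this $s$ we have $\eta\ge1/Z_s$ and $\omega_{k+1}<1/Z_{s+2}$. By Cramer's rule, $\cC_s$ is spanned by integral vectors with coordinates $Z_s^{O(1)}$.

\emph{Step 2, The commutant commutes with a conjugate of $\bT$.} Apply \eqref{e:rec} to the $R\ge Y^{2/3}$ usable primes in $[Y,2Y]$, where $Y=Z_{s+1}^{1/10}$. Suppose that $t,ta\in\cE$ and that $\gamma=\gamma(t,a)$ does not preserve $U$. Then $W^+(t)$ contains $U+\gamma^{-1}U$, which has dimension greater than $k$. By Lemma~\ref{l:height} there are $Z_{s+1}^{O(1)}$ possible $\gamma$. So for each $a$ these $t$ have measure at most $Z_{s+1}^{O(1)}\omega_{k+1}\le\eta^2/4$.

Hence there is a point $t\in\cE$ and at least $\eta^2R/2\ge Z_s^2$ primes $q$ such that, for some $q'$, the element $\gamma(t,a_qa_{q'}^{-1})$ preserves $U$. These elements have height at most $Z_{s+1}$, so they fix every $C\in\cC_{s+1}=\cC_s$. Let $C$ be one of our spanning vectors. By \eqref{e:star} it lies in $\End(W)^-(t)$ modulo each of these primes. If it did not lie in $\End(W)^-(t)$, then by \eqref{e:heights} there could be only $O(\log DZ_s)$ such primes. So it lies in $\End(W)^-(t)$. Being rational, it lies in $\End(W)^+(t)$ as well. Thus $\cC_s$ commutes with $\bT_t=\sigma_t\bT\sigma_t^{-1}$.

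\emph{Step 3, The commutant does not commute with $\bG_1$.} The space $W\otimes E$ carries an invariant positive definite Hermitian form. The orthogonal projection onto $U$ belongs to $\cC_s\otimes E$. If $\cC_s$ commuted with $\bG_1$, then $U$ would be a representation of the adjoint group, so $\bT_t$ would have determinant one on it. As $U\subset W^+(t)$, the torus would act trivially on $U$. So would its normal closure, which is the whole adjoint group. But $W$ has no invariants.

\emph{Step 4, A small endomorphism.} Some spanning vector $C$ of $\cC_s$ is therefore fixed by $\bT_t$ and not by $\bG_1$. Its stabilizer $\goh$ in $\Lie\bG_1$ is a proper subalgebra containing $\Lie\bT_t$. By Lemma~\ref{l:lie} and two applications of Cramer's rule, there is $C_1\in\End(L_i)$ of norm $Z_s^{O(1)}$ that commutes with $\goh$ but not with $\bG_1$. The map $\sigma_t^{-1}C_1\sigma_t$ commutes with $\bT$ and preserves $t_fL$. So it preserves $L$. This gives $\cpl(\Pi)\le Z_s^{O(1)}\le Z^{O(1)}$, a contradiction if $A_0$ is large.
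\end{proof}

\subsection{Reduction modulo most primes}
Put $c_1=1/(3d)$. Call a usable prime $q\in[Y,2Y]$ \emph{good} if all the sets
\[
\{t:i(t)=i,\ v\in W^\pm(t)\bmod q\},\qquad\{t:\ell^\pm(t)\bmod q=\ell\}
\]
have measure at most $Y^{-c_1}$. Here $v$ ranges over the non-zero vectors of $W$ modulo $q$. The second family occurs only in case (S), with $\ell$ a line in $\bF_q^2$.

\begin{lemma}\label{l:good}
For $Y_0\le Y\le m^{1/A_0}$ there are at least $Y^{1/2}$ good primes in $[Y,2Y]$.
\end{lemma}
\begin{proof}
Choose $t_1,\dots,t_d$ independently according to $\mu$, and consider the event that they all have the same index $i$. As long as the intersection of the spaces $W^+(t_j)$ chosen so far is non-zero, Proposition~\ref{p:closing} shows that the next point fails to lower its dimension with probability at most $1/Y$. So the full intersection is non-zero with probability at most $d/Y$. If it is zero, then by \eqref{e:heights} a non-zero minor of size $D^{O(1)}$ shows that the intersection of the reductions is zero for all but $O(\log D)$ primes.

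On average over the usable $q\in[Y,2Y]$, the reductions therefore have a common non-zero vector with probability $\ll Y^{-1}+Y^{-2/3}\log D\ll Y^{-1/2}$. The same holds for $W^-$ and for $\ell^\pm$. For at least half of the usable primes all these probabilities are at most $Y^{-1/3}$. For such a prime, the $d$-th power of the measure of each set in the definition is at most $Y^{-1/3}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:nondiv}]
Only case (S) needs a proof. Let $q\in[Y,2Y]$ be good and let $a=a_q$. If $y(t)>Y^5$, then \eqref{e:siegel} fails, so $\gamma_2$ is upper triangular. By \eqref{e:rankone}, one of $\ell^-(t)$ and $\ell^+(ta)$ reduces to the first coordinate axis. Each of these events has measure at most $Y^{-c_1}$.
\end{proof}

\section{The Dynamical Argument}\label{s:dyn}

\subsection{Generation modulo $p$}
Let $a=a_qa_{q'}^{-1}$ be a shift of scale $Y$. Let $t_1,\dots,t_d$ be points with the same values of $i(t)$, of $i(ta)$, and of the image of $\gamma(t,a)$ in $\bG/\bG^+$. We call them \emph{generic} if, modulo $q$,
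\[
\textstyle\bigcap_jW^-(t_j)=0\qquad\text{and}\qquad\bigcap_jW^+(t_ja)=0.
\]
In case (S) we require in addition that the lines $\ell^-(t_j)$ are distinct modulo $q$, and likewise the lines $\ell^+(t_ja)$. Put $\gamma_j=\gamma(t_j,a)$ and $\delta_{jk}=\gamma_j^{-1}\gamma_k\in\bG^+(\bQ)$.

\begin{proposition}\label{p:gen}
If $t_1,\dots,t_d$ are generic, then the $\delta_{jk}$ generate $\bar\cG_p$ for all but $O(\log Y)$ usable primes $p\le m$.
\end{proposition}
\begin{proof}
Let $\Gamma$ be the group generated by the $\delta_{jk}$.

\emph{Step 1, Characteristic zero.} Suppose that $\Gamma$ fixes a non-zero $v\in W$. Then $v'=\gamma_jv$ does not depend on $j$. Scale $v$ so that $v$ and $v'$ are integral at $q$ and one of them is non-zero modulo $q$. Then \eqref{e:star} contradicts genericity. So $\Gamma$ and $\bG_1^+$ have the same commutant on $W_0$. Both act semisimply, hence they span the same subalgebra of $\End(W_0)\otimes\bC$.

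In case (S) let $j\ne k$. By \eqref{e:rankone}, the second component of $q^4\delta_{jk}$ reduces to a matrix of rank one with image $\ell^-(t_j)$ and kernel $\ell^-(t_k)$. So this component of $\delta_{jk}$ has eigenvalues of $q$-adic absolute values $q^{\pm4}$, and its eigenlines reduce to these two lines. Thus the Zariski closure of the projection of $\Gamma$ contains three tori whose Lie algebras span $\mathfrak{sl}_2$. The projection is therefore Zariski dense.

So for $\mathbf F=\bG_1^+$, and in case (S) also for $\mathbf F=\SL_2$, the groups $\Gamma$ and $\mathbf F$ span the same algebra on $\gof\oplus\gof^{\otimes r}$, where $\gof=\Lie\mathbf F$.

\emph{Step 2, A single factor.} This algebra is spanned by words of bounded length in the $\delta_{jk}$, and these have height $Y^{O(1)}$. Considering a non-zero minor, we see that their span keeps its dimension modulo $p$ for all but $O(\log Y)$ primes. By smoothness, the span of $\mathbf F(\bar\bF_p)$ has at most that dimension. So the reduction $\Gamma_p$ of $\Gamma$ in this factor has the same invariant subspaces in $(\gof\oplus\gof^{\otimes r})\otimes\bar\bF_p$ as $\mathbf F$. We may assume that $p$ is large.

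The logarithms of the elements of order $p$ in $\Gamma_p$ span a $\Gamma_p$-invariant subspace of $\gof\otimes\bar\bF_p$. It is therefore an ideal. Nori's theorem \cite[Thm.~B]{Nori} states, for large $p$, that the elements of order $p$ in $\Gamma_p$ generate the same group as the $\bF_p$-points of order $p$ of the algebraic group generated by the one-parameter groups through them. So if the ideal is everything, then $\Gamma_p$ is the whole corresponding factor of $\bar\cG_p$.

Otherwise the ideal commutes with a simple ideal $\gof'$. Then $\Gamma_p$ acts on $\gof'$ through a group of order prime to $p$. By Jordan's theorem, all irreducible $\Gamma_p$-subquotients of $\gof'^{\otimes r}$ have dimension at most $r$. But $\mathbf F$ has an irreducible subquotient there whose highest weight is $r$ times the highest root, and its dimension exceeds $r$. This is a contradiction.

\emph{Step 3, The product in case \textup{(S)}.} Suppose that $\Gamma$ maps onto both factors of $\bar\cG_p$ but not onto their product. By Goursat's lemma, it identifies $\operatorname{PSL}_2(\bF_p)$ with a simple quotient of the first factor. Automorphisms of $\operatorname{PSL}_2(\bF_p)$ come from $\operatorname{PGL}_2(\bF_p)$. So modulo $p$ the eigenvalues of $\Ad\delta_{12}$ on $\mathfrak{sl}_2$ are also eigenvalues on $\gog$.

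In characteristic zero, the two non-trivial eigenvalues on $\mathfrak{sl}_2$ have $q$-adic absolute values $q^{\pm8}$. Those on $\gog$ have absolute values between $q^{-4}$ and $q^4$, since $a_q$ acts on $\gog$ with eigenvalues $1$ and $q^{\pm2}$. The corresponding resultant is thus a non-zero rational number of height $Y^{O(1)}$. It vanishes modulo $p$, which happens for only $O(\log Y)$ primes.
\end{proof}

\subsection{Expansion}
The following is proved in Appendix~\ref{a:exp}.

\begin{proposition}\label{p:exp}
For every $\tau>0$ there is $c=c(n,\tau)>0$ such that the following holds for all large usable $p$. Let $\nu$ be a probability measure on $\cG_p$ with $\nu(gH)\le p^{-\tau}$ for all $g$ and all subgroups $H$ whose image in $\bar\cG_p$ is proper. Let $B,B'\subset\Theta_p$ have density at most $\sigma$. Then the set of $\delta$ for which $B\cap\delta^{-1}B'$ has density greater than $\sigma(\sigma+p^{-c})$ has $\nu$-measure at most $p^{-\tau/2}$.
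\end{proposition}

\subsection{Proof of Proposition \ref{p:flat}}
Put $\tau=1/(5d)$ and let $c$ be as in Proposition~\ref{p:exp}. Define
\[
s_0=\varepsilon,\qquad s_j=s_{j-1}+\tfrac12\min\{s_{j-1},c\}.
\]
As $|\Theta_p|\le p^{O(1)}$, there is $1\le h\ll\log(1/\varepsilon)$ such that a subset of $\Theta_p$ of density at most $P^{-s_h}$ is empty, for all usable $p\le2P$. Put $\alpha=\varepsilon^{A_2}$. For large $A_2$ we have $2^h\alpha\le\tau/(100h)$. We may assume that $P^\alpha\ge4$, since otherwise there is nothing to prove. Put $R=\lceil P^{1/(100h)}\rceil$, so that $R^{2h}\le P^{1/30}$.

\emph{Step 1, A tree of partitions that does not depend on $p$.} Put $N_0=|\cZ|$. For $1\le j\le h$ define
\[
Y_j=(N_{j-1}P)^{2/c_1},\qquad N_j=N_{j-1}^2Y_j^{A_3},
\]
with a large constant $A_3$. Then $\log Y_h\le e^{O(h)}\log(N_0P)$. So $Y_h\le m^{1/A_0}$ if $A_2$ is large. By Lemma~\ref{l:good} we can choose $R$ good primes in $[Y_j,2Y_j]$. Let $\mathcal A_j$ be the set of shifts $a_qa_{q'}^{-1}$ formed from two of them.

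To each sequence $\mathbf a=(a^{(1)},\dots,a^{(j)})\in\mathcal A_1\times\dots\times\mathcal A_j$ we attach two partitions by induction. Let $z$ be the cell map of the fine partition attached to the first $j-1$ terms, or of $\cZ$ if $j=1$. Write $a=a^{(j)}$.
\begin{itemize}
\item The \emph{coarse} partition records $z(t)$, $z(ta)$ and the image of $\gamma(t,a)$ in $\bG/\bG^+$.
\item The \emph{fine} partition records $z(t)$, $z(ta)$ and $\gamma(t,a)$.
\end{itemize}
Given $i(t)$ and $i(ta)$, equation \eqref{e:cocycle} determines the image in $\bG/\bG^+$ up to a root of unity in $E$. So the coarse partition has at most $6N_{j-1}^2$ cells. The fine partition has at most $N_j$ cells, by Lemma~\ref{l:height}.

\emph{Step 2, Choosing $p$.} Call a coarse cell $C$ \emph{heavy} if $\mu(C)\ge N_{j-1}^{-2}P^{-1}$. The other cells have total measure at most $6/P$. The prime $q$ is good and $\mu$ is invariant under $a$. So on a heavy cell each event in the definition of a good prime, for $t$ or for $ta$, has conditional probability at most $Y_j^{-c_1}/\mu(C)\le1/P$. As in the proof of Lemma~\ref{l:good}, $d$ independent points of $C$ are then generic with probability $1-O(1/P)$.

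Let $\pi_p(C)$ be the probability that the resulting elements $\delta_{jk}$ fail to generate $\bar\cG_p$. By Proposition~\ref{p:gen}, its average over the usable $p\in[P,2P]$ is $\ll P^{-1}+P^{-2/3}\log m\ll P^{-3/5}$. There are at most $2P^{1/30}$ sequences $\mathbf a$. So we can fix $p$ such that
\[
\sum_{\mathbf a}\ \sum_{C\text{ heavy}}\mu(C)\pi_p(C)\le P^{-1/2}.
\]

Call a heavy cell \emph{regular} if $\pi_p(C)\le P^{-1/4}$. For each $\mathbf a$, the coarse cells that are not regular have total measure $O(P^{-1/4})$. On a regular cell fix one value $\gamma_0$ of $\gamma(t,a)$, and let $\nu_C$ be the distribution of $\gamma_0^{-1}\gamma(t,a)$ in $\cG_p$. If $d$ samples lie in a coset $gH$, then all $\delta_{jk}$ lie in $H$. So if $H$ has proper image in $\bar\cG_p$, then $\nu_C(gH)^d\le\pi_p(C)$. Thus $\nu_C$ satisfies the hypothesis of Proposition~\ref{p:exp}.

\emph{Step 3, Shrinking the sparse sets.} Suppose that the conclusion of the proposition fails for this $p$. We show by induction on $0\le j\le h$ that there is a sequence $\mathbf a$ of length $j$, with fine cell map $z$, and there are sets $B_z$ of density at most $P^{-s_j}$, such that
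\[
\cE=\{t:\theta_p(t)\in B_{z(t)}\}\quad\text{has measure}\quad\eta>4P^{-2^j\alpha}.
\]
The case $j=0$ is our assumption. Assume the claim for some $j<h$. As $\eta\ge4/R$, inequality \eqref{e:rec} gives $a\in\mathcal A_{j+1}$ such that the set of $t\in\cE$ with $ta\in\cE$ has measure at least $\frac34\eta^2$. For these $t$, equation \eqref{e:theta} gives
\[
\theta_p(t)\in B_{z(t)}\cap\gamma(t,a)^{-1}B_{z(ta)}.
\]
The set on the right depends only on the cell of $t$ in the new fine partition.

On each regular coarse cell, apply Proposition~\ref{p:exp} to $B_{z(t)}$ and $\gamma_0^{-1}B_{z(ta)}$. Outside a set of $t$ of measure $O(P^{-\tau/2})$, the intersection has density at most
\[
P^{-s_j}(P^{-s_j}+P^{-c})\le P^{-s_{j+1}}.
\]
We assign the intersection to the new fine cell when it satisfies this bound, and assign the empty set otherwise. The exceptional measure is less than $\eta^2/4$, because $2^{j+1}\alpha\le\tau/100$. So the new set $\cE$ has measure at least $\eta^2/2>4P^{-2^{j+1}\alpha}$. This completes the induction.

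For $j=h$ all the sets $B_z$ are empty, and yet $\eta>0$. This contradiction proves the proposition, and with it Theorem~\ref{t:dyn}.\qed

\section{Descent on the Discriminant}

Theorem~\ref{t:dyn} says nothing when $m$ is very small compared to $D$. We deal with this by replacing $\Pi$ with a plane of much smaller discriminant. We are in case (O), and write $\mu_\Pi$ for $\mu$. Let $f$ have level one and $\|f\|\le1$.

\begin{proposition}\label{p:descent}
Let $m$ be large, $\Delta\le m\le\cpl(\Pi)$ and $\log D>(\log m)^{10}$. Then there is a plane $\Pi'\subset V$ with $\cpl(\Pi')\ge m$, whose discriminant satisfies $\log D'\ll(\log D)^{1/2}$, such that
\[
|\mu_\Pi(f)-\mu_{\Pi'}(f)|\ll\exp\bigl(-(\log D)^{1/3}\bigr).
\]
\end{proposition}
\begin{proof}
Let $A$ be valid in Theorem~\ref{t:dyn} for all ranks up to $n$, and put $\cL=\log\log16D$.

\emph{Step 1, An intermediate group.} Let $\cC(T)$ be the span of the elements of $\End(L)$ that have norm at most $e^T$ and commute with $\bT$. Among the numbers $T=(\log D)^{1/2}\cL^{-(A+1)s}$ with $0\le s\le n^2$, there is one for which
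\[
\cC:=\cC(T)=\cC(T'),\qquad T'=T/\cL^{A+1}.
\]
Note that $\Delta\le m\le e^{T'}$. As $\Delta C^*\in\End(L)$ for $C\in\End(L)$, the space $\cC$ is closed under adjoints.

For $C\in\cC$ define $\lambda(C)\in E$ by $Cw=\lambda(C)w$. Let $U\subset V\otimes E$ be the common eigenspace of $\cC$ for these eigenvalues. Let $V'\supset\Pi$ be the rational subspace with $V'\otimes E=U+\bar U$, and put $L'=L\cap V'$. Every element of $\cC$ preserves $V'$ and $V'^\perp$. There are two cases.
\begin{itemize}
\item If $\lambda(\cC)=\bQ$, put $\bH=\Spin(V')$ and $u=1$.
\item Otherwise there is a skew $J\in\cC\cap\End(L)$ of norm $e^{O(T')}$ with $\lambda(J)\ne0$. On $V'$ we have $J^2=-u$ with $u=e^{O(T')}$. Let $\bH$ be the centralizer of $J$ in $\Spin(V')$.
\end{itemize}
In both cases Cramer's rule gives $\Delta'=\det L'\le e^{O(T')}$. Since $\Delta'<D$, we have $V'\ne\Pi$. So $(L',\Pi,\bH)$ is an instance of case (O) or (U). As $\cC$ commutes with $\bH$, we have:
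\begin{equation}\label{e:generic}
\text{if }C\in\End(L),\ \|C\|\le e^T,\text{ and }C\text{ commutes with }\bT,\text{ then }C\text{ commutes with }\bH.
\end{equation}

\emph{Step 2, Equidistribution in the $\bH$-orbit.} Let $\operatorname{pr}$ be the orthogonal projection onto $V'$. Then $\Delta'\operatorname{pr}(L)\subset L'$. So the restriction of $f$ to $\bH(\bQ)\backslash\bH(\bA)$ has level $\Delta'$ with respect to $L'$. Also $\Delta'C'\operatorname{pr}\in\End(L)$ for every $C'\in\End(L')$. Hence \eqref{e:generic} shows that the complexity of $\Pi$ relative to $(L',\bH)$ is at least $e^T/\Delta'\ge e^{T/2}$. Let $m_\bH$ be the Haar probability measure on $\bH(\bQ)\backslash\bH(\bA)$. Theorem~\ref{t:dyn} gives
\begin{equation}\label{e:stage}
|\mu_\Pi(f)-m_\bH(f)|\ll e^{O(T')}\exp\bigl(-T/2\cL^A\bigr)\ll\exp\bigl(-(\log D)^{1/3}\bigr).
\end{equation}

\emph{Step 3, A smaller plane.} Consider the planes spanned by $x,y\in L'$, where we take $y=Jx$ in the unitary case. The elements $x\wedge y$ span $\Lie\bH$. So if $C\in\End(L)$ does not commute with $\bH$, then $[C,x\wedge y]$ is a non-zero quadratic polynomial in the coordinates. There are at most $e^{O(T)}$ such $C$ of norm at most $e^T$. By the Schwartz--Zippel lemma, we can choose coordinates of size $e^{O(T)}$ in a reduced basis of $L'$ at which neither $x\wedge y$ nor any of these polynomials vanishes.

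The resulting plane $\Pi'$ has $\log D'\ll T$. Its torus $\bT'<\bH$ satisfies \eqref{e:generic}, so \eqref{e:stage} holds for $\Pi'$ as well. Finally, suppose that $C\in\End(L)$ has norm less than $m$ and commutes with $\bT'$. Then it commutes with $\bH$, hence with $\bT$, and so it is scalar. Thus $\cpl(\Pi')\ge m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dyn2}]
We may assume that $m$ is large and $\Delta\le m$. Apply Proposition~\ref{p:descent} repeatedly, with the same $m$, until $\log D\le(\log m)^{10}$. At each step $(\log D)^{1/3}$ is at least halved, so the errors add up to $O(\exp(-(\log m)^3))$. For the last plane we have $\log\log16D\ll\log\log m$, and Theorem~\ref{t:dyn} finishes the proof.
\end{proof}

\appendix
\section{Expansion Modulo \texorpdfstring{$p^4$}{p4}}\label{a:exp}

We prove Proposition~\ref{p:exp} by the method of \cite{BG}. Write $\cG=\cG_p$ and $\bar\cG=\bar\cG_p$. The latter is an almost direct product of at most three quasisimple groups of Lie type and bounded rank. We use the following results, in which $K\ge2$ is a real number.
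\begin{enumerate}
\item \cite[Lemma~1.4.1]{Tao} Let $\nu$ be a symmetric probability measure on a finite group with $\|\nu*\nu\|_2>K^{-1}\|\nu\|_2$. Then there is a $K^{O(1)}$-approximate subgroup $\mathcal A$ with $|\mathcal A|\le K^{O(1)}\|\nu\|_2^{-2}$ and $\nu(g\mathcal A)\ge K^{-O(1)}$ for some $g$.
\item \cite[Thm.~8.1]{BGGT} A $K$-approximate subgroup of $\bar\cG$ either has size at least $K^{-O(1)}|\bar\cG|$, or is covered by $K^{O(1)}$ cosets of a proper subgroup.
\item \cite{NP} If all non-trivial representations of a finite group have dimension at least $k$, then $\mathcal A^3$ is the whole group for every subset $\mathcal A$ of density greater than $k^{-1/3}$.
\end{enumerate}

Let $\gof$ be the Lie algebra of $\bG^+$ over $\bF_p$, and let $\cK_j$ be the kernel of reduction modulo $p^j$ in $\cG$. Then $\cK_j/\cK_{j+1}\cong\gof$ for $j=1,2,3$. The algebra $\gof$ is perfect. It is spanned by nilpotent elements $\mathsf e$ with $\mathsf e^3=0$ and $(\operatorname{ad}\mathsf e)^3=0$, namely the logarithms of Eichler transformations or of transvections. The one-parameter groups $\exp(s\mathsf e)$ generate $\bar\cG$.

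\begin{lemma}\label{l:lift}
For large $p$, if a symmetric set $B\subset\cG$ containing $1$ maps onto $\bar\cG$, then $B^{O(1)}=\cG$.
\end{lemma}
\begin{proof}
Choose a section $\psi:\bar\cG\to B$. Let $\Sigma\subset\gof=\cK_1/\cK_2$ be the set of all conjugates of the elements $\psi(g)\psi(g')\psi(gg')^{-1}$. It is represented in $B^5$. Let $\mathfrak a$ be its span. Then $\psi$ is a homomorphism modulo the preimage of $\mathfrak a$ in $\cK_1$. By the binomial theorem, the $p$-th power of any lift of $\exp\mathsf e$ is $1+p\mathsf e$ modulo $p^2$. So $\mathfrak a$ contains every $\mathsf e$, and $\mathfrak a=\gof$.

For $x\in\Sigma$ we have $\Ad(\exp s\mathsf e)x-\Ad(\exp(-s\mathsf e))x=2s[\mathsf e,x]$. Thus $\Sigma-\Sigma$ contains the lines $\bF_p[\mathsf e,x]$, and these span $\gof$. So $B^{O(1)}$ covers $\cK_1/\cK_2$. Every element of $\gof$ is a sum of $\dim\gof$ brackets. Taking commutators, we therefore cover $\cK_2/\cK_3$ and $\cK_3$ as well.
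\end{proof}

In particular, $\cG$ is generated by the corresponding one-parameter groups over $\bZ/p^4\bZ$. Each of these is normalized by elements that multiply its parameter by an arbitrary square of a unit. A non-trivial representation of $\cG$ contains a non-trivial character of one of these groups, together with its conjugates. So it has dimension at least $(p-1)/2$.

\begin{proof}[Proof of Proposition \ref{p:exp}]
Let $\check\nu$ be the image of $\nu$ under inversion. Put $\nu_1=\check\nu*\nu$ and $\nu_{j+1}=\nu_j*\nu_j$. All these measures satisfy the hypothesis on $\nu$. Let $K=p^\rho$, with $\rho>0$ small in terms of $n$ and $\tau$. Since $|\cG|^{-1}\le\|\nu_j\|_2^2\le1$, there is $j\ll1/\rho$ with $\|\nu_{j+1}\|_2>K^{-1}\|\nu_j\|_2$.

Let $\mathcal A$ be the approximate subgroup given by (1). By the hypothesis, its image in $\bar\cG$ is not covered by $K^{O(1)}$ cosets of a proper subgroup. By (2) and (3), $\mathcal A^3$ maps onto $\bar\cG$. Lemma~\ref{l:lift} gives $\mathcal A^{O(1)}=\cG$, so $|\mathcal A|\ge K^{-O(1)}|\cG|$. Hence $\|\nu_j\|_2^2\le p^{1/2}/|\cG|$. For a non-trivial irreducible unitary representation $\pi$, Plancherel's formula now gives
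\[
\|\pi(\nu)\|^{2^{j+1}}=\|\pi(\nu_j)\|^2\le\frac{|\cG|\,\|\nu_j\|_2^2}{\dim\pi}\ll p^{-1/2}.
\]
So $\|\pi(\nu)\|\le p^{-c}$. As $\cG$ is transitive on $\Theta_p$, the $\nu$-average of the density of $B\cap\delta^{-1}B'$ is at most $\sigma^2+p^{-c}\sigma$.

Suppose that the exceptional set in the proposition had measure greater than $p^{-\tau/2}$. The normalized restriction of $\nu$ to it would satisfy the hypothesis with $\tau/2$ in place of $\tau$. Taking for $c$ the constant that belongs to $\tau/2$, this contradicts the bound on the average.
\end{proof}

\section{A Hermitian Obstruction}\label{a:example}

The following example shows that $m(M)$ cannot be replaced by $\min M$ in Theorem~\ref{t:main} or Corollary~\ref{c:lg}. Let $\mathcal O$ be the endomorphism ring of the supersingular elliptic curve with $j=0$ in characteristic $11$. It is a maximal order in the quaternion algebra ramified at $11$ and $\infty$. Its unit group has order $6$, so it contains no square root of $-1$. Let $L=\mathcal O$ with the bilinear form $\operatorname{tr}(x\bar y)$. For a prime $p\ne2,11$, let $M_p$ be the binary lattice with Gram matrix $\operatorname{diag}(2p,2p)$. Then $\min M_p=2p$ and $u(M_p)=1$.

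\begin{proposition}
The lattice $M_p$ is primitively represented by the spinor genus of $L$, but not by $L$.
\end{proposition}
\begin{proof}
For $\ell\ne11$ we have $\mathcal O_\ell=\operatorname{Mat}_2(\bZ_\ell)$. The matrices $\left(\begin{smallmatrix}p&0\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&-1\\p&0\end{smallmatrix}\right)$ span a primitive copy of $M_p$ there. The ring $\mathcal O_{11}$ contains $\bZ_{11}[\sqrt{-1}]$, which has an element $\alpha$ of norm $p$. So we may take $\alpha$ and $\sqrt{-1}\,\alpha$ at $11$. Hence the genus of $L$ represents $M_p$ primitively. The maps $x\mapsto\alpha x\alpha'^{-1}$, with $\alpha,\alpha'\in\mathcal O_\ell^\times$ of equal norm, realize all units as spinor norms. So the genus is a single spinor genus \cite[102:9]{OMeara}.

Suppose that $\alpha,\beta\in\mathcal O$ are orthogonal, have reduced norm $p$, and span a primitive sublattice. Modulo $p$ they span a plane of singular matrices in $\operatorname{Mat}_2(\bF_p)$. The matrices in such a plane have a common kernel or a common image. So one of $\alpha\bar\beta$ and $\bar\alpha\beta$ is divisible by $p$. The quotient is an element of $\mathcal O$ of norm $1$ and trace $0$, that is, a square root of $-1$. This is impossible.
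\end{proof}

\begin{thebibliography}{ELMW25}
\bibitem[AES16a]{AES} M.~Aka, M.~Einsiedler, U.~Shapira, \emph{Integer points on spheres and their orthogonal lattices}, Invent. Math. 206 (2016).
\bibitem[AES16b]{AESgrids} M.~Aka, M.~Einsiedler, U.~Shapira, \emph{Integer points on spheres and their orthogonal grids}, J. Lond. Math. Soc. 93 (2016).
\bibitem[BBR26]{BBR} V.~Blomer, F.~Brumley, M.~Radziwi\l\l, \emph{Joint Linnik problems}, arXiv:2603.05609.
\bibitem[BG08]{BG} J.~Bourgain, A.~Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $\SL_2(\bF_p)$}, Ann. of Math. 167 (2008).
\bibitem[BGGT15]{BGGT} E.~Breuillard, B.~Green, R.~Guralnick, T.~Tao, \emph{Expansion in finite simple groups of Lie type}, J. Eur. Math. Soc. 17 (2015).
\bibitem[BGK06]{BGK} J.~Bourgain, A.~Glibichuk, S.~Konyagin, \emph{Estimates for the number of sums and products and for exponential sums in fields of prime order}, J. Lond. Math. Soc. 73 (2006).
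\bibitem[BL03]{BL} J.~Bourgain, E.~Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. 233 (2003).
\bibitem[Clo03]{Clozel} L.~Clozel, \emph{D\'emonstration de la conjecture $\tau$}, Invent. Math. 151 (2003).
\bibitem[DSP90]{DSP} W.~Duke, R.~Schulze-Pillot, \emph{Representation of integers by positive ternary quadratic forms and equidistribution of lattice points on ellipsoids}, Invent. Math. 99 (1990).
\bibitem[Duk88]{Duke} W.~Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass forms}, Invent. Math. 92 (1988).
\bibitem[EL19]{EL} M.~Einsiedler, E.~Lindenstrauss, \emph{Joinings of higher rank torus actions on homogeneous spaces}, Publ. Math. IH\'ES 129 (2019).
\bibitem[ELMW25]{ELMW} M.~Einsiedler, E.~Lindenstrauss, A.~Mohammadi, A.~Wieser, \emph{Effective equidistribution of semisimple adelic periods and representations of quadratic forms}, arXiv:2503.21068.
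\bibitem[EMMV20]{EMMV} M.~Einsiedler, G.~Margulis, A.~Mohammadi, A.~Venkatesh, \emph{Effective equidistribution and property $(\tau)$}, J. Amer. Math. Soc. 33 (2020).
\bibitem[ERW19]{ERW} M.~Einsiedler, R.~R\"uhr, P.~Wirth, \emph{Distribution of shapes of orthogonal lattices}, Ergodic Theory Dynam. Systems 39 (2019).
\bibitem[EV08]{EV} J.~Ellenberg, A.~Venkatesh, \emph{Local-global principles for representations of quadratic forms}, Invent. Math. 171 (2008).
\bibitem[Gal71]{Gallagher} P.~X.~Gallagher, \emph{A larger sieve}, Acta Arith. 18 (1971).
\bibitem[Iwa87]{Iwaniec} H.~Iwaniec, \emph{Fourier coefficients of modular forms of half-integral weight}, Invent. Math. 87 (1987).
\bibitem[KWY26]{KWY} W.~Kim, A.~Wieser, P.~Yang, \emph{Representations of binary quadratic forms by quaternary quadratic forms}, arXiv:2604.19437.
\bibitem[Lin68]{Linnik} Yu.~V.~Linnik, \emph{Ergodic properties of algebraic fields}, Springer, 1968.
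\bibitem[Maa59]{Maass} H.~Maass, \emph{\"Uber die Verteilung der zweidimensionalen Untergitter in einem euklidischen Gitter}, Math. Ann. 137 (1959).
\bibitem[Nor87]{Nori} M.~Nori, \emph{On subgroups of $\operatorname{GL}_n(\bF_p)$}, Invent. Math. 88 (1987).
\bibitem[NP11]{NP} N.~Nikolov, L.~Pyber, \emph{Product decompositions of quasirandom groups and a Jordan type theorem}, J. Eur. Math. Soc. 13 (2011).
\bibitem[OAI26]{QRH} OpenAI, \emph{The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane $\Re s>7/8$}, preprint, September 30, 2026, github.com/openai/math.
\bibitem[O'M63]{OMeara} O.~T.~O'Meara, \emph{Introduction to quadratic forms}, Springer, 1963.
\bibitem[Sch98]{Schmidt} W.~M.~Schmidt, \emph{The distribution of sublattices of $\bZ^m$}, Monatsh. Math. 125 (1998).
\bibitem[Tao15]{Tao} T.~Tao, \emph{Expansion in finite simple groups of Lie type}, Grad. Stud. Math. 164, Amer. Math. Soc., 2015.
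\bibitem[Ven10]{Venkatesh} A.~Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).
\end{thebibliography}

\end{document}
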